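\documentclass[reprint,amsmath,amssymb,aps,prl]{revtex4-1}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\EFG}{E_{\mathrm{FG}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Equation of State and Pauli Blocking in Interacting\\ Two-Dimensional Homogeneous Fermi Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive rigorous results for the equation of state (EOS) and the momentum distribution of homogeneous two-dimensional (2D) Fermi gases with attractive contact interactions.
We first prove a closed-form inequality between the energy and the occupation of low momentum states, which holds at any temperature and interaction strength.
It yields a lower bound on the EOS that retains the Fermi pressure and, in three dimensions, shows that the Bertsch parameter exceeds $0.20$.
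We then prove matching upper and lower bounds on the 2D ground state energy through second order in $1/\ln(k_Fa)$ in the thermodynamic limit.
Finally, we determine the momentum distribution of the exact ground state to the same order and find a central occupation of $1-0.2085/\ln^2(k_Fa)$.
\end{abstract}

\maketitle

Fermi gases in box potentials give direct access to the EOS and the momentum distribution of uniform quantum matter \cite{Mukherjee,Hueck}.
In 2D, Hueck \emph{et al.}\ measured both quantities for a non-interacting gas and observed Pauli blocking \cite{Hueck}.
They also recorded the momentum distribution of an attractive gas, for which the comparison with theory remained qualitative.
The interacting EOS has been measured in harmonic traps \cite{EOSexp}, computed by quantum Monte Carlo (QMC) methods \cite{Bertaina,Shi} and expanded diagrammatically to second \cite{Bloom,ERZ} and third order \cite{Beane}.
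Yet these expansions start from a normal Fermi sea, which is unstable for any attraction, and they come without a bound on their error.

Rigorous results mostly concern repulsive gases.
In 2D the first-order energy is established \cite{LSS}, while at second order we know only of an upper bound \cite{HSS}.
In three dimensions (3D) the second-order energy has been proved \cite{GHNS} and the momentum distribution has been analyzed \cite{BGLL}.
For attractive contact interactions, even the stability of the gas was open until very recently, when Goto used spin-reflection positivity \cite{Lieb} to prove $E\ge-E_B\sqrt{N_\up N_\dn}$ in 2D and $E\ge0$ for the unitary gas in 3D \cite{Goto}.
Here $E_B$ is the dimer binding energy.
These bounds do not depend on the density, so they contain neither the Fermi pressure nor information on Pauli blocking.

Here, we obtain both for the attractive gas.
We give an explicit bound that holds throughout the crossover from fermions to dimers, and we determine the energy and the momentum distribution to second order at weak coupling.
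All proofs are given in the Supplemental Material.

We consider $N$ atoms of mass $m$ in an equal mixture of two spin states, in a periodic box of area $A$.
The zero-range attraction is fixed by $E_B=\hbar^2/ma^2$.
We write $k_F^2=2\pi N/A$, $\varepsilon_k=\hbar^2k^2/2m$, $E_F=\varepsilon_{k_F}$ and $\EFG=NE_F/2$, and denote the occupation of momentum states by $f(k)$.
The thermodynamic limit is always taken at fixed $k_Fa$.

Our first result connects the energy $E$ of an arbitrary state to its Pauli blocking.
For $k_Fa>1$, let $s\in(0,1)$ solve
\begin{equation}
s\,[1+\ln(s\,k_F^2a^2)]=1 ,
\label{eq:s}
\end{equation}
and let $\bar f\le1$ be the average of $f(k)$ over spin and momentum with weight $[(1-s)E_F-\varepsilon_k]_+$, where $x_+=\max(x,0)$.
Then
\begin{equation}
\frac{E}{\EFG}\ \ge\ 1-2s-s^2+(1-s)^2\,(1-\bar f).
\label{eq:bound}
\end{equation}
No assumption on temperature or equilibrium is needed.
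A measured energy therefore guarantees a minimum occupation of low momentum states, and a measured depletion guarantees a minimum energy.

Setting $\bar f=1$ gives a lower bound on the EOS.
It joins the bound of Ref.~\cite{Goto} at $k_Fa=1$ and is strictly stronger for all $k_Fa>1$.
For small $\alpha=1/\ln(k_Fa)$ it equals $1-\alpha+O(\alpha^2\ln\alpha)$, whereas the earlier bound tends to zero.
Table~\ref{tab} compares both with published QMC energies.
Applied to the unitary gas in 3D, the same argument shows that the ratio of the ground state energy to that of the ideal gas, the Bertsch parameter, obeys
\begin{equation}
\xi>0.20 .
\label{eq:xi}
\end{equation}
This improves on $\xi\ge0$ \cite{Goto}; the measured value is close to $0.37$ \cite{Ku}.

\begin{table}
\caption{\label{tab}Bounds on the EOS: The middle columns give energies in units of $\EFG$. The QMC values are taken from Ref.~\cite{Shi}, whose coupling $x$ corresponds to $\ln(k_Fa)=x-0.116$. The last column follows from inserting them into Eq.~(\ref{eq:bound}).}
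\begin{ruledtabular}
\begin{tabular}{ccccc}
$\ln(k_Fa)$ & Ref.~\cite{Goto} & Eq.~(\ref{eq:bound}) & QMC & $\bar f\ge$\\ \hline
1.48 & $-0.104$ & 0.190 & 0.372 & 0.57\\
2.73 & $-0.009$ & 0.547 & 0.647 & 0.84\\
6.23 & $-10^{-5}$ & 0.810 & 0.843 & 0.96
\end{tabular}
\end{ruledtabular}
\end{table}

Next, we determine the ground state energy $E_0$ at weak coupling.
The inequality behind Eq.~(\ref{eq:bound}) allows us to eliminate all high momenta without perturbation theory.
Combining the resulting lower bound with a trial state, we find
\begin{equation}
\frac{E_0}{\EFG}=1-\alpha+\Big(\frac34-\ln2\Big)\alpha^2+\tO(\alpha^{5/2}),
\label{eq:eos}
\end{equation}
where $\tO$ denotes a bound up to a constant times a power of $\ln(1/\alpha)$.
The coefficients are those of diagrammatic theory \cite{Bloom,ERZ,Beane}.
What is new is that Eq.~(\ref{eq:eos}) is proved from both sides for the exact ground state of the infinite system, whatever its order.

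We now turn to the momentum distribution.
Let $f_0(k)$ be the Fermi step, and define for $|k|<k_F$
\begin{equation}
F(k)=\frac1{\pi^2}\int\frac{d^2p\,d^2k'}{(k'^2+p'^2-k^2-p^2)^2},
\label{eq:F}
\end{equation}
where $p'=k+p-k'$ and the domain is $|p|<k_F<|k'|,|p'|$.
For $|k|>k_F$ these inequalities are reversed.
This is the 2D form of Belyakov's perturbative expression \cite{Belyakov}.
We prove that every state with energy $E\le E_0+\Delta\,\EFG$ satisfies, for each spin component and each fixed $R$,
\begin{multline}
\int_{|k|\le Rk_F}\frac{d^2k}{k_F^2}\,\Big|\frac{k^2}{k_F^2}-1\Big|\;
\Big|\,|f(k)-f_0(k)|-\alpha^2F(k)\Big|\\
\le\tO\big(\alpha^{9/4}+\alpha\sqrt\Delta+\Delta\big).
\label{eq:mom}
\end{multline}
For $\Delta\ll\alpha^2$ the error is smaller than the signal $\alpha^2F$.
Equation~(\ref{eq:mom}) then fixes the depletion below $k_F$ and the population above it, in the ground state as well as in sufficiently cold thermal states.

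At the center of the distribution the integral can be carried out:
\begin{equation}
F(0)=\ln2-\frac{3}{2\pi}\mathrm{Cl}_2\Big(\frac\pi3\Big)=0.2085\ldots,
\label{eq:F0}
\end{equation}
with $\mathrm{Cl}_2(x)=\sum_{n\ge1}\sin(nx)/n^2$.
We have not found this value in the literature.
Since $F$ is continuous at $k=0$, the occupation averaged over a small disk around the origin is $1-0.2085\,\alpha^2$ to leading order.

As an illustration, the parameters of Ref.~\cite{Hueck} ($a_{\rm 3D}/l_z=-0.56$, $l_z=0.37\,\mu$m) correspond to $a\approx6.4\,\mu$m \cite{Petrov}.
For densities of $0.25$ to $0.75\,\mu\mathrm{m}^{-2}$ per spin this gives $\ln(k_Fa)=2.4$ to $3.0$ and a central depletion of only 2 to 4\%.
This supports the thermal interpretation of the reduced central occupation given there.
The number is an estimate, since we neglect transverse excitations and have not evaluated the constants in the $\tO$ terms.

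In summary, we have extended the EOS and the Pauli blocking of the ideal homogeneous 2D Fermi gas to the attractive gas, with proven error bounds.

Equation~(\ref{eq:bound}) contains no unknown constant and can be tested by combining matter wave focusing with a measurement of the energy.
Our expansions do not resolve the exponentially narrow region around $k_F$ in which Cooper pairs form, and we have not derived the EOS at finite temperature.
Both are natural next steps.

\clearpage
\onecolumngrid
\begin{center}
\textbf{\large Supplemental Material}
\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

\section{Model and Conventions}

We set $\hbar=2m=k_F=1$ and work on a torus of side $\ell$ and area $A=\ell^2$.
For a cutoff $K$ we define the fields $\psi_{\sigma K}(x)=A^{-1/2}\sum_{|k|\le K}e^{ikx}c_{k\sigma}$ and the pair field $B_K=\psi_{\dn K}\psi_{\up K}$.
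The Hamiltonian acts on the modes $|k|\le\Lambda$ and reads
\begin{equation}
H=\sum_{k,\sigma}k^2n_{k\sigma}-g_\Lambda\int B_\Lambda^\dagger B_\Lambda\,dx,\qquad g_\Lambda=\frac{4\pi}{\ln(\Lambda a)} .
\end{equation}
This is the usual regularization of the contact interaction with $E_B=2/a^2$.
We let $\Lambda\to\infty$ first and $\ell\to\infty$ afterwards.
All statements hold for both upper and lower limits, and the integral in Eq.~(\ref{eq:mom}) is the limit of the corresponding sum.
We choose $N$ such that the Fermi sea $|\mathrm{FS}\rangle$ fills the modes $|k|\le1$.
Then $\rho=N/2A$ and $\EFG/A$ both equal $1/4\pi+O(1/\ell)$.

For an operator field $O(x)$ and a given state we write $|O|^2=A^{-1}\int\av{O^\dagger O}dx$.
We often use $|O_1O_2|\le\sup_x\|O_1(x)\|\,|O_2|$ and the fact that the annihilation operator of an orbital $v$ has norm $\|c(v)\|=\|v\|$.
The letter $C$ denotes constants, and $X\lesssim Y$ means $X\le C[\ln(1/\alpha)]^CY$.

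\section{The Pair Inequality}

Let $\mathcal S$ be a finite set of momenta, $B_{\mathcal S}$ the pair field with both momenta in $\mathcal S$, and $w_k>0$ arbitrary weights.
In any dimension,
\begin{equation}
\int B_{\mathcal S}^\dagger B_{\mathcal S}\,dx\le\Pi\sum_{k\in\mathcal S,\sigma}w_kn_{k\sigma},\qquad
\Pi=\frac1A\sum_{k\in\mathcal S}\frac1{2w_k}.
\label{pair}
\end{equation}
When $w_k$ is the lattice dispersion plus a constant, this is the inequality underlying Ref.~\cite{Goto}.
We need the freedom to choose $\mathcal S$ and $w_k$, and give a different proof.
Its first step is Lieb's spin-reflection argument \cite{Lieb}.

It suffices to consider a pure state, with Schmidt decomposition $\sum_i\sqrt{p_i}\,|i\rangle_\up|i\rangle_\dn$ and reduced states $\omega_\sigma$.
Let $v$ be an orbital with momenta in $\mathcal S$ and $M_\sigma=c_\sigma^\dagger(v)c_\sigma(v)$.
In terms of Schatten norms, the Cauchy--Schwarz inequality gives
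\begin{equation}
\av{M_\up M_\dn}=\sum_{ij}\sqrt{p_ip_j}\,(M_\up)_{ij}(M_\dn)_{ij}
\le\prod_\sigma\|\omega_\sigma^{1/4}M_\sigma\omega_\sigma^{1/4}\|_2
=\prod_\sigma\|\omega_\sigma^{1/4}c_\sigma^\dagger(v)\|_4^2 .
\end{equation}
Let $\gamma_\sigma$ be the one-body density matrix restricted to $\mathcal S$, so that $\av{M_\sigma}=\av{v,\gamma_\sigma v}$.
Dropping the spin index, consider the analytic family $Z(z)=\omega^{z/2}c^\dagger(\gamma^{1/4-z/2}v)$ on the strip $0\le\mathrm{Re}\,z\le1$.
Powers of $\omega$ are taken on its support.
If $\gamma$ is singular, we add a positive constant to it and remove it at the end.
For $\mathrm{Re}\,z=0$ the operator norm of $Z$ is at most $\|\gamma^{1/4}v\|$.
For $\mathrm{Re}\,z=1$ its Hilbert--Schmidt norm is at most $\|\gamma^{1/2}\gamma^{-1/4}v\|$, which is the same number.
By the three-lines theorem for Schatten norms \cite{Simon}, a common bound on these two norms also bounds $\|Z(1/2)\|_4$.
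Hence
\begin{equation}
\av{M_\up M_\dn}\le\av{v,\gamma_\up^{1/2}v}\av{v,\gamma_\dn^{1/2}v}.
\end{equation}
We take for $v$ the delta function at $x$ projected onto $\mathcal S$.
This gives $\av{B_{\mathcal S}^\dagger B_{\mathcal S}}\le(D_\up^2+D_\dn^2)/2$ with $D_\sigma(x)=\gamma_\sigma^{1/2}(x,x)$.
Parseval's identity and the Cauchy--Schwarz inequality yield
\begin{equation}
\int D^2dx=\frac1A\sum_q\Big|\sum_k\gamma^{1/2}_{k,k+q}\Big|^2
\le\sum_q\Big[\frac1A\sum_k\frac1{w_k+w_{k+q}}\Big]\sum_k(w_k+w_{k+q})\,|\gamma^{1/2}_{k,k+q}|^2 .
\end{equation}
The bracket is at most $\Pi$, because $4/(w+w')\le1/w+1/w'$.
The remaining sums give $2\sum_kw_k\gamma_{kk}$, which proves Eq.~(\ref{pair}).

\section{Bounds at Arbitrary Interaction Strength}

We apply Eq.~(\ref{pair}) to all modes, with $w_k=s+(k^2-\varepsilon_0)_+$ and $s,\varepsilon_0>0$.
Whenever $g_\Lambda\Pi\le1$, we obtain
\begin{equation}
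H\ge\sum_{k,\sigma}(k^2-w_k)n_{k\sigma}=(\varepsilon_0-s)N-\sum_{k,\sigma}(\varepsilon_0-k^2)_+\,n_{k\sigma}.
\label{op}
\end{equation}
In 2D, $8\pi\Pi=\varepsilon_0/s+\ln[(\Lambda^2+s-\varepsilon_0)/s]+O(1/\ell)$.
The condition therefore holds for large $\Lambda$ and $\ell$ if $\varepsilon_0<s\ln(sa^2)$, and in the limit we may take $\varepsilon_0=s\ln(sa^2)$.
The last sum in Eq.~(\ref{op}) has expectation $\bar f\varepsilon_0^2\EFG$.
The choice (\ref{eq:s}) gives $\varepsilon_0=1-s$ and thus $E/\EFG\ge2(1-2s)-(1-s)^2\bar f$, which is Eq.~(\ref{eq:bound}).
For $\bar f=1$ this choice maximizes the bound, which is strictly increasing in $s$ at the value $s=1/a^2$ that reproduces Ref.~\cite{Goto}.

In 3D, unitarity corresponds to $1/g_\Lambda=A^{-1}\sum_{0<|k|\le\Lambda}1/2k^2$, where $A\to\infty$ is now the volume.
We put $\varepsilon_0=k_0^2$ and $\varepsilon_0-s=x^2k_0^2$.
Integration gives
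\begin{equation}
\Pi-\frac1{g_\Lambda}\to\frac{k_0}{4\pi^2}\Big[\frac1{3(1-x^2)}+x\,\mathrm{artanh}\,x-1\Big].
\end{equation}
For $x=0.62$ the bracket is $0.5415+0.4495-1<0$.
Equation~(\ref{op}) with $n_{k\sigma}\le1$ then gives $E/N\ge x^2k_0^2-\frac25k_0^5$.
Choosing $k_0^3=x^2$, we find $\xi\ge x^{10/3}>0.203$.

\section{Excitations Below a Cutoff}

From now on $\alpha$ is small.
We set $\eta=\alpha^2$ and $K=\alpha^{-n_0}$, with a large constant $n_0$ fixed below, and assume $\ell\ge\alpha^{-6}$.
Let $e_k=\max(|k^2-1|,\eta)$, and let $\nu_{k\sigma}$ equal $n_{k\sigma}$ for $|k|>1$ and $1-n_{k\sigma}$ otherwise.
To probe the momentum distribution later, we allow for arbitrary numbers $|\varphi_{k\sigma}|\le1/2$ and define
\begin{equation}
\cE=\sum_{|k|\le K,\sigma}(1+\varphi_{k\sigma})\,e_k\,\nu_{k\sigma},\qquad \kappa=\av{\cE}/A .
\end{equation}
The number of modes with $e_k\le E$ is at most $CAE$.
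In particular, replacing $|k^2-1|$ by $e_k$ changes energies by at most $C\eta^2A$.

We split $\psi_{\sigma K}=p_\sigma+h_\sigma^\dagger$ into modes outside and inside the Fermi sea.
The four fields $d_i\in\{p_\up,h_\up,p_\dn,h_\dn\}$ anticommute and annihilate $|\mathrm{FS}\rangle$, and $\|h_\sigma\|^2=\rho$.
The density fluctuation is $\delta n_\sigma=p_\sigma^\dagger p_\sigma-h_\sigma^\dagger h_\sigma+p_\sigma^\dagger h_\sigma^\dagger+h_\sigma p_\sigma$.
Let $N_>$ count the atoms with $|k|>K$.
Using $N=2\rho A$, we have for any $g$
\begin{equation}
\sum_{|k|\le K,\sigma}k^2n_{k\sigma}-g\int B_K^\dagger B_K\,dx
=\EFG-g\rho^2A+\sum_{|k|\le K,\sigma}|k^2-1|\,\nu_{k\sigma}-gU-(1-g\rho)N_>,
\label{ph}
\end{equation}
where $U=\int\delta n_\up\delta n_\dn\,dx$.
We write $U=V+U'$ with $V=W+W^\dagger$ and $W=\int h_\up p_\up h_\dn p_\dn\,dx$.
Every term of $U'$ is, up to a sign, a normal-ordered product with two or three distinct fields on one side and the remaining ones on the other.

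The basic estimates are
\begin{equation}
|d_i|\le C\kappa^{1/4},\qquad |d_{i_1}\cdots d_{i_r}|\lesssim\kappa^{1/2}\quad(r\ge2,\ \text{distinct fields}).
\label{basic}
\end{equation}
They remain valid if the modes are multiplied by factors of modulus at most one.
The first follows by separating the modes with $e_k\le\sqrt\kappa$ from the others.
For the second, we split each field into the $O(\ln(1/\alpha))$ shells $E_j\le e_k<2E_j$, $E_j=2^j\eta$.
We group the terms by the factor that lies in the highest shell $j$ and move this factor to the right, where it gives $|d^{(j)}|\le C(\kappa/E_j)^{1/2}$.
Each other factor is a partial sum over shells with norm at most $CE_j^{1/2}$.
Since hole fields are bounded, hole energies are at most one, and only two fields are particle fields, their product also has norm at most $CE_j^{1/2}$.
Summing over $j$ proves the claim.

It follows that
\begin{equation}
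|\av{V}|\lesssim A\kappa^{1/2},\qquad |\av{U'}|\lesssim A(\kappa^{3/4}+\kappa),\qquad |B_K-B_2|\lesssim\kappa^{1/2}.
\label{apriori}
\end{equation}
For the last bound, note that each term of $B_K-B_2$ contains a particle field $p'$ restricted to $|k|>2$, for which $|p'|\le C\kappa^{1/2}$.
Its partner is either bounded or another particle field.

We remove $V$ by a unitary transformation of the type used for repulsive gases in Refs.~\cite{FGHP,GHNS,HSS}, from which we also take the following integral representation.
Let $d_i(x,t)$ be the field with each mode multiplied by $\exp[-t(1+\varphi_{k\sigma})e_k]$, and let $W(t)$ be built from these fields.
For $0<g\le C\alpha$ we put
\begin{equation}
X=\int_0^\infty W(t)\,dt,\qquad S=g(X^\dagger-X).
\end{equation}
Then $S$ conserves momentum and both atom numbers, and $[\cE,S]=gV$.
Along the flow $e^{\tau S}$ we thus have $|d\kappa/d\tau|\lesssim\alpha\kappa^{1/2}$, so the property $\kappa\lesssim\alpha^2$ is preserved for $|\tau|\le1$.
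Integration by parts gives
\begin{equation}
e^{-S}(\cE-gV)e^{S}=\cE-g^2\int_0^1\tau\,e^{-\tau S}\big([X,W^\dagger]+\mathrm{h.c.}\big)e^{\tau S}d\tau .
\label{sw}
\end{equation}
By Wick's theorem, $[X,W^\dagger]=AI_\ell[\varphi]+\mathcal R$.
The fully contracted term is
\begin{equation}
I_\ell[\varphi]=\frac1{A^3}\sum\frac1{\sum_{i=1}^4(1+\varphi_i)e_i},
\end{equation}
where the sum runs over one hole and one particle of each spin with zero total momentum and $|k_i|\le K$.
The remainder $\mathcal R$ is a sum of terms
\begin{equation}
\pm\int dt\,dx\,dy\;\Big[\prod_{i\in\mathcal C}G_i(x-y,t)\Big]\,P^\dagger(y,0)\,P(x,t).
\end{equation}
Here $\mathcal C$ contains one, two or three of the fields, $P$ is the product of the others, and $G_i(x-y,t)=\{d_i(x,t),d_i^\dagger(y,0)\}$.

The Fourier coefficients of $G_i$ lie in $[0,1]$.
By the mode count, $G_i(0,t)$ and $\|d_i(x,t)\|^2$ are at most $Cm(t)$, where $m(t)=\min(K^2,1/t)e^{-\eta t/4}$ and $\int m\,dt\lesssim1$.
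For holes they are also at most $C$.
Convolution with $\prod_{\mathcal C}G_i$ has norm at most the product of all but one of the $G_i(0,t)$, and we omit a particle line if there is one.
For two or three contractions this norm is at most $Cm(t)$, and Eq.~(\ref{basic}) bounds the term by $\tO(\kappa+\kappa^{1/2})A$.
For one contraction the norm is at most one, while $|P(0)|\lesssim\kappa^{1/2}$ and $|P(t)|\le Cm(t)\kappa^{1/4}$.
Altogether, $|\av{\mathcal R}|\lesssim A(\kappa^{1/2}+\kappa)$.

We insert this into Eq.~(\ref{sw}) and add $-gU'$ using Eq.~(\ref{apriori}).
Every state with $\kappa\lesssim\alpha^2$ then satisfies
\begin{equation}
\av{\cE-gU}/A=\av{e^{S}\cE e^{-S}}/A-g^2I_\ell[\varphi]+\tO(\alpha^{5/2}).
\label{second}
\end{equation}
The first term on the right is nonnegative.
It vanishes for $\psi_0=e^S|\mathrm{FS}\rangle$, which has $\kappa\lesssim\alpha^2$.

\section{Lower Bound on the Energy}

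We consider $H^\varphi=H+\sum_{|k|\le K,\sigma}\varphi_{k\sigma}e_k\nu_{k\sigma}$ and set $g=g_K$.
As in Ref.~\cite{LSS}, the kinetic energy at high momenta is spent on renormalizing the interaction.
We write $B_\Lambda=B_K+B_\times+B_>$, where $B_\times$ has one momentum above $K$ and $B_>$ has two.
We apply Eq.~(\ref{pair}) to $K<|k|\le\Lambda$ with $w_k=k^2-\delta K^2$ and $\delta=\alpha^{1/2}$.
For large $\Lambda$ and $\ell$,
\begin{equation}
\frac1{g'}:=\frac1{g_\Lambda}-\Pi=\frac1g+O(\delta),\qquad g'=g+O(\alpha^{5/2}).
\end{equation}
The triangle and Cauchy--Schwarz inequalities give $g_\Lambda|B_\Lambda|^2\le g'|B_K+B_\times|^2+|B_>|^2/\Pi$.
With $y=K^2\av{N_>}/A$, we obtain
\begin{equation}
\frac{\av{H}}A\ge\frac1A\sum_{|k|\le K,\sigma}k^2\av{n_{k\sigma}}+\delta y-g'|B_K+B_\times|^2 .
\end{equation}

It remains to remove $B_\times$.
Since $\|\psi_{\sigma K}\|\le CK$, we have $|B_\times|\le Cy^{1/2}$.
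Its overlap with $B_K-B_2$ is therefore $\lesssim(\kappa y)^{1/2}$.
The field $B_2$ is bounded and carries total momentum at most $4$, so it overlaps only with those terms of $B_\times$ whose lower momentum exceeds $K-4$.
The field restricted to this shell has norm at most $CK^{1/2}$, and the overlap is at most $C(y/K)^{1/2}$.
Hence
\begin{equation}
g'|B_K+B_\times|^2\le g'|B_K|^2+\delta y/2+\tO(\alpha^{3/2})(\kappa+1/K).
\end{equation}
The remaining $\delta y/2$ absorbs the last term of Eq.~(\ref{ph}), which leaves
\begin{equation}
\av{H^\varphi}/A\ge\EFG/A-g'\rho^2+\av{\cE-g'U}/A-\tO(\alpha^{3/2})\kappa-C\alpha^3 .
\end{equation}
If $\kappa$ exceeds $\alpha^2$ by a sufficiently high power of $\ln(1/\alpha)$, the two terms involving the state have a nonnegative sum by Eq.~(\ref{apriori}).
Otherwise Eq.~(\ref{second}) applies.
Since $0\le I_\ell\lesssim1$, every state satisfies
\begin{equation}
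\av{H^\varphi}/A\ge\EFG/A-g\rho^2-g^2I_\ell[\varphi]-\tO(\alpha^{5/2}),
\label{lower}
\end{equation}
uniformly in $\varphi$.

\section{Evaluation of the Second-Order Term}

The summand of $I_\ell[0]$ is piecewise smooth.
For bounded momenta its size is at most $C/\eta$ and its gradient at most $C/\eta^2$, and at large momenta these decay as $k^{-2}$ and $k^{-3}$.
Replacing the sum by an integral thus costs $\tO(\eta^{-2}/\ell)\le\tO(\alpha^2)$.

Replacing $e_i$ by $|k_i^2-1|$ changes the integrand only where some $|k_i^2-1|<\eta$.
For bounded momenta we bound the integrand by $|k_i^2-1|^{-1/2}|k_j^2-1|^{-1/2}$, using $k_i$ and a second momentum $k_j$ as integration variables.
For large momenta we bound it by $C/k^2$.
The change is $\tO(\eta^{1/2})=\tO(\alpha)$.

Let $p,p'$ be the holes and $k$, $k'=p+p'-k$ the particles.
The energy denominator is $2(k-p)\cdot(k-p')$.
We take principal values and expand the Pauli factor as $1-f_0(k)-f_0(k')+f_0(k)f_0(k')$.
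The last term vanishes, since the denominator is odd under $(p,p')\leftrightarrow(k,k')$.
The first gives $(\rho^2/4\pi)\ln(2K/|p-p'|)+O(1/K)$, to be averaged over two points of the unit disk, for which $\ln|p-p'|$ has mean $-1/4$.
The two middle terms give $-\rho^3$ times the mean of $1/[(k-p)\cdot(k-p')]$ over three points of the disk.
The projection of $p'$ onto the direction of $k-p$ has a semicircle distribution, whose Hilbert transform is $2x$ for $|x|\le1$.
Averaging over $p'$ thus gives $2k\cdot(k-p)/|k-p|^2$, which becomes $1$ after symmetrization in $k$ and $p$.
Hence
\begin{equation}
I_\ell[0]=\frac{\rho^2}{4\pi}\Big(\ln K+\ln2-\frac34\Big)+\tO(\alpha).
\label{I}
\end{equation}
Since $g=4\pi\alpha/(1+\alpha\ln K)$, the terms $\ln K$ cancel in Eq.~(\ref{lower}).
This proves the lower bound in Eq.~(\ref{eq:eos}).

\section{Upper Bound on the Energy}

The state $\psi_0$ lacks pair correlations at distances below $1/K$.
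We add them in a small box, where a single high momentum pair suffices, and then tile the system with such boxes, as in Refs.~\cite{Robinson,HSS}.

Two observations simplify this.
First, we restore the modes $|k|>\Lambda$ as non-interacting modes of energy $\Lambda$.
Their occupation is conserved, and $H\ge-CN$ uniformly in $\Lambda$ by Eq.~(\ref{op}).
A trial energy that stays bounded as $\Lambda\to\infty$ is therefore also an upper bound for the original model.
We denote the extended dispersion by $\tilde\varepsilon_k\le k^2$ and the kinetic energy by $T$.
Second, consider a product $\Psi$ of states with fixed atom numbers in disjoint boxes.
Its kinetic energy is additive.
The vector $B_\Lambda(x)\Psi$ splits into orthogonal parts labeled by the boxes from which the two atoms are taken.
Dropping the parts with two different boxes raises the energy, so the total energy is at most the sum of the box energies.

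We take $\psi_0$ with $\varphi=0$ and $g=g_K$ on a torus of side $\ell_0=\alpha^{-6}$.
Let $\chi$ be a smooth real function supported in $Q=[-1,\ell_0+1]^2$, equal to one on $[1,\ell_0-1]^2$, with $\sum_{j\in\mathbb Z^2}\chi(x+j\ell_0)^2=1$ and with derivatives bounded independently of $\ell_0$.
Multiplication by $\chi$ maps periodic orbitals isometrically into $L^2(Q)$, and we identify states with their images.
This adds $\int|\nabla\chi|^2|v|^2$ to the kinetic energy of an orbital $v$, and hence $O(\ell_0)$ to that of $\psi_0$.
Let $\mathcal L$ be the image of the modes $|k|\le K$.

Let $0\le\theta\le1$ be supported in $[2,\ell_0-2]^2$ and equal to one on $[3,\ell_0-3]^2$, again with bounded derivatives.
We define the vectors
\begin{equation}
\Xi(x)=g\,\theta(x)B_2(x)\psi_0=\sum_{|q|\le4}\theta_q(x)\,\Xi_q,\qquad\theta_q(x)=\theta(x)e^{iqx}.
\end{equation}
The relative wave function of the pair is $u=\zeta u_0$.
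Here $\zeta$ is smooth, supported in the unit disk and equal to one at the origin, and $\hat u_0(r)=1/2r^2$ for $|r|>K+\sqrt K$ and zero otherwise.
Since $\hat\zeta$ decays faster than any power,
\begin{equation}
|\hat u(r)|\le\frac C{K^2+r^2},\qquad
\hat u(r)=\begin{cases}O(K^{-n})\ \text{for every }n,&|r|\le K+\sqrt K/2,\\[2pt] 1/2r^2+O(|r|^{-3}),&|r|\ge K+2\sqrt K.\end{cases}
\label{u}
\end{equation}
The pair function $\Phi_q(x,x')=\theta_q(\frac{x+x'}2)\,u(x-x')$ is supported where $\chi=1$.
Its Fourier transform is $\hat\theta_q(k+k')\,\hat u(\frac{k-k'}2)$.
If $|k|\le K$ or $|k'|\le K$, then either $|k+k'|>\sqrt K$ or $|k-k'|/2\le K+\sqrt K/2$, and one of the two factors is smaller than any power of $1/K$.
Removing these Fourier coefficients on the small torus therefore gives a function $\tilde\Phi_q$ that is orthogonal to $\mathcal L$ in both variables.
The difference $\tilde\Phi_q-\Phi_q$ is smooth and, with all its derivatives, smaller than any power of $1/K$.
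Our trial state is
\begin{equation}
\Psi=\psi_0+\sum_q\int dx\,dx'\,\tilde\Phi_q(x,x')\,\psi_\up^\dagger(x)\psi_\dn^\dagger(x')\,\Xi_q ,
\end{equation}
where $\psi_\sigma$ is the field without cutoff.

Let $\Pi_0=\ln(\Lambda/K)/4\pi$.
By Eq.~(\ref{u}), for every total momentum $P$ on the large torus and uniformly in large $\Lambda$, both sums
\begin{equation}
\frac1A\sum_k|\hat u(k-P/2)|^2(\tilde\varepsilon_k+\tilde\varepsilon_{P-k}),\qquad
\frac1A\sum_{|k|,|P-k|\le\Lambda}\hat u(k-P/2)
\label{sums}
\end{equation}
equal $\Pi_0+O[(1+|P|)^2K^{-1/2}]$.
The modes above $\Lambda$ contribute only $O(1/\Lambda)$ to the first sum at fixed $P$.
The errors are summed against the rapidly decaying $\hat\theta_q(P)$.
We write $\epsilon=\ell_0^CK^{-1/2}$, where $C$ does not depend on $n_0$, and fix $n_0$ such that $\epsilon\le\alpha^3$.

The two parts of $\Psi$ have zero and two atoms outside $\mathcal L$, so $T$ does not connect them.
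The pair function has squared norm at most $C\ell_0^2/K^2$.
The norms and kinetic energies of the $\Xi_q$ are bounded by a fixed power of $\ell_0$, because they arise from $\psi_0$ by removing atoms.
Hence $\|\Psi\|^2=1+O(\epsilon)$, and the first sum in Eq.~(\ref{sums}) gives
\begin{equation}
\av{\Psi,T\Psi}\le\sum_{k,\sigma}k^2\av{n_{k\sigma}}_{\psi_0}+\Pi_0\int\|\Xi\|^2dx+O(\ell_0).
\end{equation}
Let $Y(x)$ be the part of $B_\Lambda(x)\Psi$ with no atom outside $\mathcal L$.
For large $\Lambda$, the second sum gives $Y=\chi^2B_K\psi_0+\Pi_0\Xi+O(\epsilon)$ in $L^2(dx)$.
We now use
\begin{equation}
-g_\Lambda\|B_\Lambda\Psi\|^2\le-g_\Lambda\|Y\|^2\le\|\Xi\|^2/g_\Lambda-2\,\mathrm{Re}\av{\Xi,Y}.
\end{equation}
The divergent terms combine to $1/g_\Lambda+\Pi_0-2\Pi_0=1/g$.
As $\psi_0$ is translation invariant and $|B_K|\le C$, replacing $\theta$ by one costs $O(\ell_0)$.
With all expectations taken in $\psi_0$, we arrive at
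\begin{equation}
\frac{\av{\Psi,H\Psi}}{\ell_0^2\|\Psi\|^2}\le\frac1{\ell_0^2}\sum_{k,\sigma}k^2\av{n_{k\sigma}}-g|B_K|^2+g|B_K-B_2|^2+O(1/\ell_0).
\end{equation}
The third term is $\tO(\alpha^3)$ by Eq.~(\ref{apriori}).
By Eqs.~(\ref{ph}), (\ref{second}) and (\ref{I}), the first two terms are at most $1/4\pi$ times the right-hand side of Eq.~(\ref{eq:eos}).

Finally, we cover a fraction $1-C/\ell_0$ of the large torus with copies of $Q$.
For large enough $C$ this uses fewer than $N/2$ atoms of each spin, and the deficit is $O(A/\ell_0)$.
We place the missing atoms in disjoint orbitals in the uncovered area, at an energy $O(1)$ each.
This changes the energy per area by $O(1/\ell_0)$ and completes the proof of Eq.~(\ref{eq:eos}).

\section{Momentum Distribution}

Let $|\varphi_{k\sigma}|\le b\le1/2$.
Applying $1/(1+z)\le1-z+2z^2$, valid for $|z|\le1/2$, to each denominator gives
\begin{equation}
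I_\ell[\varphi]\le(1+2b^2)I_\ell[0]-\frac1A\sum_{k,\sigma}\varphi_{k\sigma}e_kJ_\ell(k),\qquad
J_\ell(k)=\frac1{A^2}\sum\frac1{(\sum_ie_i)^2},
\end{equation}
where the last sum runs over the three partners of $k$.
Consider a state with $\av H\le E_0+\Delta\,\EFG$.
Subtracting the upper bound on $\av H$ from Eq.~(\ref{lower}), we find
\begin{equation}
\frac1A\sum_{k,\sigma}\varphi_{k\sigma}\,e_k\big[g^2J_\ell(k)-\av{\nu_{k\sigma}}\big]\lesssim\alpha^2b^2+\alpha^{5/2}+\Delta .
\end{equation}
This holds for all $\varphi$, so we may choose $\varphi_{k\sigma}$ as $b$ times the sign of the bracket.
With $b=\min\{1/2,(\alpha^{5/2}+\Delta)^{1/2}/\alpha\}$, we obtain
\begin{equation}
\frac1A\sum_{|k|\le K,\sigma}e_k\,\big|\av{\nu_{k\sigma}}-g^2J_\ell(k)\big|\lesssim\alpha^{9/4}+\alpha\sqrt\Delta+\Delta .
\end{equation}
For $\ell\to\infty$, $J_\ell$ converges uniformly to the corresponding integral.
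In the weighted sum over $|k|\le R$, removing the cutoff $K$ from this integral costs $O(K^{-2})$.
Removing $\eta$ costs $\tO(\alpha)$ by the estimate leading to Eq.~(\ref{I}), since the weight $|k^2-1|$ is at most one power of the energy denominator.
The resulting integral is $F(k)/(4\pi)^2$.
Together with $g=4\pi\alpha+\tO(\alpha^2)$ and $\av{\nu_{k\sigma}}=|f-f_0|$, this proves Eq.~(\ref{eq:mom}).

For $|k|<1$ the energy denominator is at least $1-k^2$, so $F$ is continuous at the origin by dominated convergence.
At $k=0$ the denominator is $-2k'\cdot p'$, and the domain is $|k'|,|p'|>1>|k'+p'|$.
The angular integrations give
\begin{equation}
F(0)=\frac1\pi\int d\ln|k'|\;d\ln|p'|\;\tan\phi ,
\end{equation}
where $\phi$ is the angle opposite the unit side in a triangle with sides $|k'|$, $|p'|$ and $1$.
We change variables to the other two angles $\phi_1,\phi_2$, using $|k'|=\sin\phi_1/\sin\phi$ and $|p'|=\sin\phi_2/\sin\phi$.
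The Jacobian is $\cot\phi_1\cot\phi_2+\cot\phi\,(\cot\phi_1+\cot\phi_2)=1$, and the domain becomes $\phi_1,\phi_2>\phi$.
Therefore
\begin{equation}
F(0)=\frac1\pi\int_0^{\pi/3}(\pi-3\phi)\tan\phi\,d\phi=-\frac3\pi\int_0^{\pi/3}\ln\cos\phi\,d\phi .
\end{equation}
The identity $-\int_0^x\ln\cos\phi\,d\phi=x\ln2-\frac12\mathrm{Cl}_2(\pi-2x)$ gives Eq.~(\ref{eq:F0}).

\end{document}
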